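\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{observation}[equation]{Observation}
\newtheorem{definition}[equation]{Definition}
\newtheorem{claim}[equation]{Claim}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VBP}{\mathsf{VBP}}
\newcommand{\VNP}{\mathsf{VNP}}

\title{Tight Lower Bounds for Information-Theoretic\\ Arithmetic Garbling}
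\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A randomized encoding of a function $f$ is a random message, computed from an input $x$, that reveals $f(x)$ and nothing more. Ishai and Kushilevitz (ICALP 2002) gave perfectly private encodings of constant degree and polynomial length for algebraic branching programs. It is a long-standing question whether such encodings exist for all small circuits.

We settle the arithmetic version of this question, in the model of Applebaum, Avron and Brzuska (JACM 2017), where the encoder uses the field as a black box. Our lower bounds allow constant statistical error, an arbitrary decoder, and encoders of any size that may divide, test for zero and toss coins. We obtain three results.
\begin{itemize}
\item \textbf{Circuits cannot be garbled efficiently.} The polynomial $x^{2^n}+y$ has a circuit with $n+1$ gates. Every encoding of it that has degree $d$ in the inputs has length at least $2^n/d$. For $d=1$ this is optimal up to one field element.
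\item \textbf{An exact characterization.} A family of polynomials of polynomial degree has constant-degree encodings of polynomial length if and only if it has polynomial-size algebraic branching programs.
\item \textbf{Tight bounds for private simultaneous messages.} For every fixed $k\ge2$, the worst-case cost of a multilinear polynomial, with $k$ parties holding $n$ variables each, is $\Theta(2^{(k-1)n/2})$ field elements. In contrast, every Boolean function has a protocol of quasipolynomial cost.
\end{itemize}
All the lower bounds follow from one structural fact: certain Jacobian minors of any encoding of $f$ form a nonzero multiple of the gradient of $f$.
\end{abstract}

\section{Introduction}

Randomized encodings replace a complicated function by a simple random one that carries the same information. The idea goes back to Yao's garbled circuits~\cite{Yao86} and was isolated by Ishai and Kushilevitz~\cite{IK00}. An encoding of $f$ is a randomized map $E$ such that $f(x)$ can be recovered from $E(x)$, while the distribution of $E(x)$ depends only on $f(x)$. Encodings of constant degree, called \emph{randomizing polynomials}, lead to constant-round secure computation~\cite{IK00,IK02} and to cryptography in $\mathsf{NC}^0$~\cite{AIK06}.

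With information-theoretic privacy, efficient general constructions stop at branching programs. Whether they can reach all polynomial-size circuits is a basic open problem of the area; see~\cite{IKP12} and, for a recent formulation, \cite[Section~1.4]{BPP26}.

The construction for branching programs is algebraic. It takes field elements as inputs, and the same formulas work over every field. Applebaum, Avron and Brzuska~\cite{AAB17} made this into a model of computation. In their \emph{arithmetic model}, the encoder is an arithmetic circuit that does not depend on the field, and the adversary is under no such restriction. We study two tasks in this model. Formal definitions are in Section~\ref{sec:prelim}.

\paragraph{Garbling.}
Here the encoding should have low degree in the inputs. The standard notion of arithmetic garbling~\cite{AIK11} is a \emph{decomposable affine} encoding, in which every coordinate has the form $u\,x_i+v$, with $u$ and $v$ depending only on the randomness. For example, $x_1x_2$ is encoded by
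\begin{equation}\label{eq:product}
(x_1+r_1,\quad x_2+r_2,\quad r_2x_1+r_1x_2+r_1r_2).
\end{equation}
The first two coordinates are uniform, and their product minus the third is $x_1x_2$. Splitting the third coordinate with an additive mask makes the encoding decomposable. The general positive result is the following.

\begin{theorem}[\cite{IK02,CFIK03}]\label{thm:IK}
If $f\in\Q[x_1,\dots,x_n]$ has an algebraic branching program of size $w$, then $f$ has a perfect decomposable affine encoding of total degree $3$, computed by a circuit of size polynomial in $w$ and $n$.
\end{theorem}

\paragraph{Private simultaneous messages.}
In a PSM protocol~\cite{FKN94,IK97}, the inputs are divided among $k$ parties who share randomness. Each party sends one message to a referee, and the messages together must form an encoding of $f$. There is no restriction on the degree. For Boolean functions with $n$ bits per party, the cost $O(2^{n/2})$ was achieved for $k=2$ in~\cite{BIKK14}, and $O(2^{(k-1)n/2})$ for infinitely many $k$ in~\cite{AL21}. Ball, Podolskii and Prior~\cite{BPP26} recently reduced the Boolean cost to quasipolynomial. The known lower bounds are at most quadratic in the input length.

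\subsection{Our results and techniques}

\subsubsection{Summary and organization}

\begin{itemize}
\item Section~\ref{sec:upper} gives the upper bounds that our lower bounds will match.
\item Section~\ref{sec:leak} expresses the information that an encoder leaks as the dimension of a space of differentials. Section~\ref{sec:framework} derives from this a determinantal identity for every encoding.
\item Section~\ref{sec:garbling} applies the identity to garbling, and Section~\ref{sec:psm} applies it to PSM protocols.
\end{itemize}

\subsubsection{The power of arithmetic garbling}

The \emph{input degree} of an encoder is its degree in $x$; its dependence on the randomness is arbitrary. Randomizing polynomials of degree $d$ have input degree at most $d$, and decomposable affine encodings have input degree at most $1$. The \emph{length} is the number of field elements that the encoder outputs.

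\begin{theorem}[Repeated squaring cannot be garbled]\label{thm:power}
Let $D,d\ge1$. Every arithmetic encoding of $x^D+y$ of input degree at most $d$ has length at least $D/d$. There is a perfect one of input degree $1$ and length $D+1$.
\end{theorem}

Taking $D=2^n$ shows, unconditionally, that Theorem~\ref{thm:IK} does not extend to arithmetic circuits, even with subexponential overhead. This example has exponential degree. For polynomials of moderate degree we prove a converse to Theorem~\ref{thm:IK}.

\begin{theorem}[Encodings yield branching programs]\label{thm:abp}
Let $f\in\Q[x_1,\dots,x_n]$ have degree $D\ge1$. If $f$ has an arithmetic encoding of length $m$ and input degree at most $d$, then $f$ has an algebraic branching program over $\Q$ of size $O\big(m^6d^3D^4(n+1)^{d+1}\big)$.
\end{theorem}

\begin{corollary}[Characterization]\label{cor:char}
Let $(f_n)$ be a family of polynomials over $\Q$ whose degree and number of variables are polynomial in $n$. The following are equivalent.
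\begin{enumerate}
\item The family has polynomial-size algebraic branching programs over $\Q$, that is, it lies in $\VBP$.
\item It has perfect decomposable affine encodings of degree $3$, computed by polynomial-size circuits.
\item It has arithmetic encodings of polynomial length and constant input degree.
\end{enumerate}
\end{corollary}

Statistical error, higher constant degree, division, zero tests, coins and unbounded computation therefore add nothing to the construction of Ishai and Kushilevitz, up to polynomial factors. All of $\VP$ can be garbled efficiently if and only if $\VP=\VBP$, and the permanent can be garbled efficiently if and only if it lies in $\VBP$. The latter is ruled out by $\VP\ne\VNP$ in characteristic zero. A separation of $\VP$ and $\VNP$ was announced in November 2026 (see the introduction of~\cite{NC26}); none of our theorems uses it.

\subsubsection{Private simultaneous messages}

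\begin{theorem}[Tight bounds for arithmetic PSM]\label{thm:psm}
Fix $k\ge2$. Suppose that $k$ parties hold $n$ variables each, and let $N=2^n$.
\begin{enumerate}
\item Every multilinear polynomial over $\Q$ has a perfect $k$-party encoding of length $O_k(N^{(k-1)/2})$.
\item For large $n$, some multilinear polynomial with integer coefficients has no $k$-party arithmetic encoding of length at most $\frac12N^{(k-1)/2}$.
\item For all but a $o(1)$ fraction of the functions $\{0,1\}^{kn}\to\{0,1\}$, every $k$-party arithmetic encoding of the multilinear extension has length $\Omega_k(N^{(k-1)/2}/\sqrt n)$.
\end{enumerate}
\end{theorem}

So the exponent $(k-1)/2$ of~\cite{BIKK14,AL21} is the right one for arithmetic protocols, and the improvement of~\cite{BPP26} has no arithmetic counterpart.

\subsubsection{Framework for lower bounds}

Our main tool is Theorem~\ref{thm:framework}. From any encoding of $f$ of length $m$, it extracts a matrix $R(x)$ with $\ell\le m$ rows and $\ell-1$ columns, and column vectors $J_1(x),\dots,J_n(x)$, such that
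\[
\det\big[\,R\mid J_i\,\big]=h\cdot\frac{\partial f}{\partial x_i}\qquad(i=1,\dots,n)
\]
for one nonzero rational function $h$. The entries are partial derivatives of the encoder at a fixed value of the randomness. They inherit its low degree, or its division among the parties.

\medskip
\noindent\textbf{Proof technique.}
Over a large field, the entropy of a rational map is governed by the rank of its Jacobian. The information that the encoding carries about $x$ is then measured by the combinations of its differentials in which the randomness cancels. Correctness forces $\dd f$ to be such a combination, and privacy forbids any other. Cramer's rule turns this into the identity above.

We have no control over the multiplier $h$, so each application must work with an unknown multiple of the gradient. We cancel $h$ by taking ratios of minors. This gives linear differential equations for $f$, which we solve coefficient by coefficient. For garbling, the solution process is itself a branching program. For PSM, it shows that $f$ is determined by few parameters.

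\subsection{Related work}

The closest result on randomizing polynomials is due to Ishai, Kushilevitz and Paskin-Cherniavsky~\cite{IKP12}. They showed that, over fields of small characteristic, efficient encodings of degree at most $2$ in the randomness exist only for functions in non-uniform $\mathsf{NC}$. Their proof counts solutions of quadratic equations. We allow any dependence on the randomness, but we work over large black-box fields.

The closest lower bounds are those of Applebaum, Avron and Brzuska~\cite{AAB17}, whose attacks also use partial derivatives. They rule out arithmetic garbling with short keys: the part of the encoding that depends on the input must grow with the number of outputs. Their bounds hold even against efficient adversaries, but they are linear, and so leave room for a polynomial-size garbling of every circuit. On the positive side, circuits over bounded integers can be garbled with computational privacy~\cite{AIK11}. For Boolean inputs, the best lower bounds are linear for two parties~\cite{FKN94,AHMS20} and quadratic for one bit per party~\cite{BHILM20,HW26}.

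Several of our ingredients are known. The relation between entropy and Jacobian rank is due to Dvir, Gabizon and Wigderson~\cite{DGW09}; see also~\cite{DGRV11}. Ranks of matrices of derivatives were used to bound algebraic communication without privacy by Abelson~\cite{Abe80} and Grigoriev~\cite{Gri08}; such bounds cannot exceed the number of inputs. Our parameter count uses the zero-pattern bound of~\cite{RBG01}. The protocol in Section~\ref{sec:psm-upper} follows the masked-tensor framework of Assouline and Liu~\cite{AL21}. What we add there is Lemma~\ref{lem:weights}, which supplies the required coefficients for every $k$.

\subsection{Discussion and open problems}

\begin{itemize}
\item Our theorems concern encoders that work over arbitrarily large fields. They do not resolve the Boolean question of~\cite{IKP12}, and they do not apply to an encoder designed for a single field.
\item We assume information-theoretic privacy. Can every arithmetic circuit be garbled in the arithmetic model, with polynomial overhead and computational privacy?
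\item The hard polynomials in Theorem~\ref{thm:psm} are not explicit. It would be interesting to have a superpolynomial bound for an explicit one.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. We write $H$ for Shannon entropy, $I$ for mutual information, and $\partial_i$ for $\partial/\partial x_i$. In estimates involving a prime $p$, implied constants may depend on everything except $p$.

\subsection{Encoders and encodings}

\begin{definition}[Encoder]
An \emph{encoder} $E$ of length $m$ is a circuit with $m$ outputs. It has inputs $x=(x_1,\dots,x_n)$, random field elements $r=(r_1,\dots,r_s)$, coins $b=(b_1,\dots,b_t)$ and rational constants. Its gates are addition, multiplication and inversion, with $0^{-1}=0$.

For a prime $p$ that divides no denominator of a constant, and for $x\in\F_p^n$, we write $E(x)$ for the output when $r\in\F_p^s$ and $b\in\{0,1\}^t$ are uniform.
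\end{definition}

The expression $z\cdot z^{-1}$ tests whether $z$ is zero. We place no bound on $s$, on $t$, or on the size of the circuit.

Let $K=\Q(x,r)$. For each $b\in\{0,1\}^t$, evaluating the circuit over the field $K$ gives a vector of rational functions $E_b\in K^m$.

\begin{observation}\label{obs:generic}
For each $b$, the output of the circuit over $\F_p$ equals $E_b(x,r)$ for all but an $O(1/p)$ fraction of the pairs $(x,r)$.
\end{observation}

\begin{proof}
For each gate whose value in $K$ is nonzero, discard the zeros of its numerator and denominator. By the Schwartz--Zippel lemma this removes an $O(1/p)$ fraction. At the remaining points, induction over the gates shows that every gate takes the value of its rational function.
\end{proof}

The encoder has \emph{input degree at most $d$} if each coordinate of each $E_b$ is a polynomial in $x$ of degree at most $d$, with coefficients in $\Q(r)$.

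Suppose that the inputs are divided into blocks $x^1,\dots,x^k$. In a \emph{$k$-party} encoder, every output is assigned to some party $j$ and is computed from $x^j$, $r$ and $b$ alone. The corresponding coordinate of $E_b$ then lies in $\Q(x^j,r)$.

\begin{definition}[Arithmetic encoding]\label{def:encoding}
Let $f\in\Q[x]$. An encoder $E$ is an \emph{$(\eps,\delta)$-encoding of $f$ over $\F_p$} if it has the following two properties.
\begin{itemize}
\item \emph{Privacy.} Whenever $x,x'\in\F_p^n$ satisfy $f(x)=f(x')$, the statistical distance between $E(x)$ and $E(x')$ is at most $\eps$.
\item \emph{Correctness.} Some function $\mathrm{Dec}:\F_p^m\to\F_p$ satisfies $\Pr[\mathrm{Dec}(E(x))=f(x)]\ge1-\delta$ for every $x\in\F_p^n$.
\end{itemize}
It is an \emph{arithmetic encoding} of $f$ if this holds for infinitely many primes $p$, for some fixed $\eps,\delta$ with $\eps+\delta<1$. It is \emph{perfect} if this holds with $\eps=\delta=0$ for all but finitely many primes.
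\end{definition}

Every statistically secure encoding in the model of~\cite{AAB17} meets this definition. The condition $\eps+\delta<1$ cannot be relaxed: an encoder may output $x$ with probability $1/2$ and the zero vector otherwise.

\subsection{Branching programs and zero patterns}

An \emph{algebraic branching program} (ABP) is a directed acyclic graph with a source and a sink, whose edges are labelled by affine forms over $\Q$. It computes the sum, over all paths from source to sink, of the product of the labels. Its size is the number of edges. Sums, products and affine substitutions cost at most the total size of the programs involved, and an edge may be replaced by another ABP.

\begin{proposition}[\cite{MV97}]\label{prop:MV}
The $\ell\times\ell$ determinant has an ABP of size $O(\ell^4)$.
\end{proposition}

The \emph{zero pattern} of a list of polynomials at a point records which of them vanish there.

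\begin{proposition}[\cite{RBG01}]\label{prop:RBG}
Over any field, $M$ polynomials of degree at most $e$ in $P$ variables have at most $\binom{Me+P}{P}\le(Me+1)^P$ zero patterns.
\end{proposition}

\section{Upper bounds}\label{sec:upper}

\subsection{Encoding a power}

We mask the input and then hide the coefficients of the resulting polynomial, in the manner of partial garbling~\cite{IW14}.

\begin{proposition}\label{prop:power-upper}
The polynomial $x^D+y$ has a perfect encoding of input degree $1$ and length $D+1$.
\end{proposition}

\begin{proof}
Let $r,a_1,\dots,a_{D-1}$ be random, and put $a_0=y$, $a_D=0$ and $z=x+r$. Write $(z-r)^D=z^D+\sum_{j<D}c_j(r)z^j$. The encoder outputs $z$ and
\[
w_j=c_j(r)+a_j-z\,a_{j+1}\qquad(0\le j<D).
\]
All outputs are affine in $(x,y)$, and telescoping gives $z^D+\sum_jw_jz^j=x^D+y$.

The value $z$ is uniform. Given $z$, the map from $(a_1,\dots,a_{D-1})$ to $(w_1,\dots,w_{D-1})$ is triangular and bijective, so the $w_j$ with $j\ge1$ are uniform too. The remaining output $w_0$ is determined by the others and by $x^D+y$.
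\end{proof}

\subsection{A protocol for multilinear polynomials}\label{sec:psm-upper}

Fix $k\ge2$. Let $M$ denote some shared random field elements. A \emph{local product} is a product of at most $k$ factors, each of which is a polynomial in $M$ and the inputs of a single party. The next lemma is a standard use of Theorem~\ref{thm:IK}.

\begin{lemma}\label{lem:local}
Let $G(x,M)$ be a list of sums of local products, with $w$ products in total. Using fresh shared randomness, the parties can send $O_k(w)$ field elements that determine $G(x,M)$ and whose distribution, for fixed $x$ and $M$, depends only on $G(x,M)$.
\end{lemma}

\begin{proof}
Within each sum, add to the products shared random masks that add up to zero. The masked products are uniform subject to having the right sum. Each has the form $v_1\cdots v_c+\mu$ with $c\le k$. By Theorem~\ref{thm:IK}, this polynomial has a perfect encoding of length $O_k(1)$ in which each coordinate depends on at most one of $v_1,\dots,v_c,\mu$. That coordinate is sent by a party who knows the relevant value. We use independent randomness for different products.
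\end{proof}

Let $\Pi$ be the set of partitions of $[2k]$ into parts of size at most $k-1$. For a family $A$ of disjoint nonempty sets of size at most $k-1$, let $\|A\|$ be the size of its union. We write $\pi\supseteq A$ if every member of $A$ is a part of $\pi$.

\begin{lemma}\label{lem:weights}
There are rational numbers $(c_\pi)_{\pi\in\Pi}$ such that
\[
\sum_{\pi\in\Pi}c_\pi=1,\qquad\text{and}\qquad\sum_{\pi\supseteq A}c_\pi=0\quad\text{whenever }1\le\|A\|\le k-2.
\]
\end{lemma}

\begin{proof}
This is a linear system with integer coefficients, so it is enough to solve it over $\C$.

For $w=(w_1,\dots,w_{k-1})\in\C^{k-1}$, give a partition the weight $\prod_\Omega w_{|\Omega|}$, where $\Omega$ runs over its parts. Let $z_j(w)$ be the total weight of the partitions of $[j]$ into parts of size at most $k-1$, with $z_0=1$. Then
\[
\sum_{j\ge0}z_j\frac{\tau^j}{j!}=\exp\Big(\sum_{i=1}^{k-1}w_i\frac{\tau^i}{i!}\Big),
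\qquad
z_{j+1}=\sum_{i=1}^{k-1}\binom{j}{i-1}w_i\,z_{j+1-i}.
\]
The $k-2$ polynomials $z_{k+2},\dots,z_{2k-1}$ in $k-1$ variables all vanish at $0$. Their common zero set therefore has positive dimension, and we choose a point $w\ne0$ in it.

Suppose that $z_{2k}(w)=0$. Then $k-1$ consecutive terms of the sequence vanish, and by the recurrence so do all later terms. The exponential of a nonconstant polynomial would then be a polynomial, which is impossible. Hence $z_{2k}(w)\ne0$.

Let $c_\pi$ be the weight of $\pi$ divided by $z_{2k}(w)$. These numbers sum to $1$. The sum over $\pi\supseteq A$ is a multiple of $z_{2k-\|A\|}(w)$, which is zero when $1\le\|A\|\le k-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psm}(1)]
Split the variables of each party into two halves, and let $q=2^{\lceil n/2\rceil}$. For each of the $2k$ halves, list its multilinear monomials in a vector $u_i$ of length $q$, padding with zeros if necessary. Each party holds two of these vectors, and
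\[
f=\langle T,u_1\otimes\dots\otimes u_{2k}\rangle
\]
for a rational tensor $T$. Write $U_\Omega=\bigotimes_{i\in\Omega}u_i$. In every tensor product, the factors are arranged by their indices in $[2k]$.

For each $\Omega\subseteq[2k]$ with $1\le|\Omega|\le k-1$, the parties share a uniform tensor $M_\Omega$ of the same shape as $U_\Omega$. Let $G$ consist of all entries of the tensors $Y_\Omega=U_\Omega+M_\Omega$, together with
\[
Z=\sum_{\pi\in\Pi}c_\pi\Big\langle T,\bigotimes_{\Omega\in\pi}Y_\Omega\Big\rangle-f(x).
\]
The $Y_\Omega$ are independent and uniform. Given them, $Z$ and $f(x)$ determine each other. So $G$ is a perfect encoding of $f$. By Lemma~\ref{lem:local}, it remains to write $G$ using $O_k(q^{k-1})$ local products.

Each entry of $Y_\Omega$ is a sum of two local products. To treat $Z$, expand every $Y_\Omega$, and let $A$ be the family of parts that contribute $M_\Omega$. The terms with $A=\emptyset$ cancel $f(x)$, which leaves
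\[
Z=\sum_{A\ne\emptyset}\Big(\sum_{\pi\supseteq A}c_\pi\Big)\Big\langle T,\ U_{C(A)}\otimes\bigotimes_{\Omega\in A}M_\Omega\Big\rangle,
\qquad C(A)=[2k]\setminus\bigcup A.
\]
By Lemma~\ref{lem:weights}, only terms with $|C(A)|\le k+1$ remain.

In each such term, some party $j$ holds all but at most $k-1$ of the vectors $u_i$ with $i\in C(A)$. Indeed, among $k+1$ vectors some party holds two, and among $k$ vectors some party holds one. Expand the term over the coordinates of the vectors not held by $j$. This gives at most $q^{k-1}$ products. Each consists of at most $k-1$ coordinates and one factor that depends only on $x^j$ and the masks. There are $O_k(1)$ families $A$, and $q\le\sqrt{2N}$.
\end{proof}

\section{Leakage via Jacobian rank}\label{sec:leak}

For $g\in K$, the differential $\dd g$ is the vector of its partial derivatives. It lies in the $K$-vector space with basis $\dd x_1,\dots,\dd x_n,\dd r_1,\dots,\dd r_s$. Let $\mathcal X$ be the span of the $\dd x_i$.

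\begin{definition}[Leakage space]
For an encoder $E$ and coins $b$, let $\Lambda_b$ be the $K$-span of the differentials of the coordinates of $E_b$. The \emph{leakage space} is $L_b=\Lambda_b\cap\mathcal X$.
\end{definition}

\begin{example}
Let $e_1,e_2,e_3$ be the coordinates of~\eqref{eq:product}. Up to scaling, the only combination of their differentials that is free of $\dd r_1$ and $\dd r_2$ is
\[
e_2\,\dd e_1+e_1\,\dd e_2-\dd e_3=x_2\,\dd x_1+x_1\,\dd x_2.
\]
So the leakage space is spanned by $\dd(x_1x_2)$.
\end{example}

We first prove the form of the entropy--rank relation of~\cite{DGW09} that we need. Let $z$ be uniform in $\F_p^a$. A function of $z$ \emph{represents} a tuple of rational functions over $\Q$ if it agrees with that tuple with probability $1-O(1/p)$.

\begin{lemma}\label{lem:entropy}
Let $Y$ represent $P\in\Q(z)^m$, and let $\rho$ be the rank of the Jacobian of $P$. Then $H(Y)=\rho\log p+O(1)$.
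\end{lemma}

\begin{proof}
We begin with the case of algebraic dependence.

\begin{claim}
Let $Y_g$ and $Y_h$ represent a rational function $g$ and a tuple $h$. If $g$ is algebraic over $\Q(h)$, then $H(Y_g\mid Y_h)=O(1)$.
\end{claim}

\begin{proof}[Proof of the claim]
Take a relation $\sum_{j=0}^ec_j(h)g^j=0$, where $e\ge1$, the $c_j$ are integer polynomials, and $c_e(h)\ne0$ in $\Q(z)$. Outside an event of probability $O(1/p)$, the same relation holds for $Y_g$ and $Y_h$, and $c_e(Y_h)\ne0$. In that case $Y_h$ leaves at most $e$ possibilities for $Y_g$. Hence $H(Y_g\mid Y_h)\le1+\log e+O(1/p)\log p$.
\end{proof}

By the Jacobian criterion in characteristic zero, $\rho$ is the transcendence degree of $\Q(P)$. Choose $\rho$ coordinates of $P$ that form a transcendence basis. Applying the claim to each of the other coordinates gives $H(Y)\le\rho\log p+O(1)$.

Extend this basis to a transcendence basis of $\Q(z)$ by a set $z'$ of $a-\rho$ variables. The claim gives $H(z\mid Y,z')=O(1)$. Therefore
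\[
a\log p=H(z)\le H(Y)+(a-\rho)\log p+O(1).\qedhere
\]
\end{proof}

\begin{lemma}[Leakage formula]\label{lem:formula}
Let $X$ be uniform in $\F_p^n$ and let $Y=E(X)$. Let $W$ be a tuple of polynomials in $\Q[x]$, and let $U\subseteq\mathcal X$ be the span of their differentials. Then
\begin{align}
I(W(X);Y)&=\Ex_b\big[\dim(L_b\cap U)\big]\log p+O(1),\label{eq:info1}\\
I(X;Y\mid W(X))&=\Ex_b\big[\dim L_b-\dim(L_b\cap U)\big]\log p+O(1).\label{eq:info2}
\end{align}
\end{lemma}

\begin{proof}
We have $I(W;Y)=H(W)+H(Y)-H(W,Y)$. Conditioning on the coins changes each entropy by at most $t=O(1)$. For fixed coins $b$, Observation~\ref{obs:generic} lets us apply Lemma~\ref{lem:entropy} with $z=(x,r)$. The coefficient of $\log p$ is
\[
\dim U+\dim\Lambda_b-\dim(U+\Lambda_b)=\dim(\Lambda_b\cap U)=\dim(L_b\cap U).
\]
This proves~\eqref{eq:info1}. Since $W(X)$ is a function of $X$, we have $I(X;Y\mid W)=I(X;Y)-I(W;Y)$. So~\eqref{eq:info2} follows by applying~\eqref{eq:info1} to the identity map and to $W$.
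\end{proof}

Finally, we convert statistical privacy into a bound on information.

\begin{lemma}\label{lem:coupling}
Let $X$ be uniform on a finite set $S$. Suppose that the conditional distributions of $Y$ given the values of $X$ are pairwise at statistical distance at most $\eps$. Then $I(X;Y)\le\eps\log|S|+1$.
\end{lemma}

\begin{proof}
Fix one of these conditional distributions. For each value of $X$, couple $Y$ optimally with a variable $Y'$ that has the fixed distribution. Then $Y'$ is independent of $X$, and the indicator $Z$ of $Y\ne Y'$ satisfies $\Pr[Z=1]\le\eps$. By the chain rule,
\[
I(X;Y)\le I(X;Y')+I(X;Z\mid Y')+I(X;Y\mid Y',Z)\le0+1+\eps\log|S|.\qedhere
\]
\end{proof}

\section{Framework for lower bounds}\label{sec:framework}

Throughout this section, $f$ is nonconstant and $E$ is an arithmetic encoding of $f$ of length $m$.

\begin{proposition}\label{prop:exact}
For some choice of the coins $b$, the leakage space is $L_b=K\,\dd f$.
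\end{proposition}

\begin{proof}
Let $p$ tend to infinity along the primes in Definition~\ref{def:encoding}, and let $X$ and $Y$ be as in Lemma~\ref{lem:formula}.

\begin{claim}
$\Pr_b[\dd f\in L_b]\ge1-\delta$.
\end{claim}

\begin{proof}[Proof of the claim]
Lemma~\ref{lem:entropy} gives $H(f(X))=\log p+O(1)$. Correctness and Fano's inequality give $H(f(X)\mid Y)\le\delta\log p+1$. By~\eqref{eq:info1} with $W=f$,
\[
\Pr_b[\dd f\in L_b]\,\log p\ge(1-\delta)\log p-O(1).
\]
The probability on the left does not depend on $p$.
\end{proof}

Call $b$ \emph{leaky} if $L_b\not\subseteq K\,\dd f$.

\begin{claim}
$\Pr_b[b\text{ is leaky}]\le\eps$.
\end{claim}

\begin{proof}[Proof of the claim]
We may assume that some $b$ is leaky, so that $n\ge2$. For each leaky $b$, choose $\alpha_b\in L_b\setminus K\,\dd f$.

There are integer linear forms $g_1,\dots,g_{n-2}$ in $x$ such that
\[
\dd f,\ \alpha_b,\ \dd g_1,\ \dots,\ \dd g_{n-2}
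\]
is a basis of $\mathcal X$ for every leaky $b$. Indeed, for each $b$ the determinant of these vectors is a nonzero polynomial over $K$ in the coefficients of the $g_i$. The product of finitely many such polynomials is nonzero at some integer point.

Put $W=(f,g_1,\dots,g_{n-2})$. The span $U$ of its differentials has dimension $n-1$ and contains no $\alpha_b$. By~\eqref{eq:info2},
\[
I(X;Y\mid W)\ge\Pr_b[b\text{ is leaky}]\,\log p-O(1).
\]
On each fiber of $W$, the input $X$ is uniform and $f$ is constant. Privacy and Lemma~\ref{lem:coupling}, averaged over the fibers, give
\[
I(X;Y\mid W)\le\eps\,H(X\mid W)+1.
\]
By Lemma~\ref{lem:entropy}, $H(X\mid W)=n\log p-H(W)=\log p+O(1)$. Now divide by $\log p$.
\end{proof}

Since $\eps+\delta<1$, some $b$ is not leaky and satisfies $\dd f\in L_b$.
\end{proof}

\begin{theorem}[Jacobian minors]\label{thm:framework}
There are an integer $1\le\ell\le m$, an $\ell\times(\ell-1)$ matrix $R$ and an $\ell\times n$ matrix $J$ over $\Q(x)$, and a nonzero $h\in\Q(x)$, such that
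\begin{equation}\label{eq:minors}
\Delta_i:=\det\big[\,R\mid J_i\,\big]=h\,\partial_if\qquad(i=1,\dots,n),
\end{equation}
where $J_i$ is the $i$th column of $J$. Moreover:
\begin{enumerate}
\item If $E$ has input degree at most $d$, then the entries of $R$ and $J$ are polynomials of degree at most $d$ and $d-1$, respectively.
\item If $E$ is a $k$-party encoder, then each row belongs to some party $j$. Its entries lie in $\Q(x^j)$, and its entries in $J$ vanish outside the columns of the block $x^j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $b$ from Proposition~\ref{prop:exact}. Choose coordinates $e=(e_1,\dots,e_\ell)$ of $E_b$ whose differentials form a basis of $\Lambda_b$.

The projection of $\Lambda_b$ to the span of the $\dd r_j$ has kernel $L_b$, which has dimension $1$. So the matrix $\partial e/\partial r$ has rank $\ell-1$. Let $\widetilde R$ consist of $\ell-1$ independent columns of this matrix, and let $\widetilde J=\partial e/\partial x$.

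Define $\lambda\in K^\ell$ by $\lambda^Tv=\det[\widetilde R\mid v]$ for all $v\in K^\ell$. Then $\lambda\ne0$, and $\lambda^T$ annihilates every column of $\partial e/\partial r$. Hence
\[
\sum_{j=1}^\ell\lambda_j\,\dd e_j=\sum_{i=1}^n\det\big[\widetilde R\mid\widetilde J_i\big]\,\dd x_i.
\]
The left side is a nonzero element of $\Lambda_b$, and the right side lies in $\mathcal X$. So both equal $\widetilde h\,\dd f$ for some nonzero $\widetilde h\in K$.

Substitute for $r$ an integer point at which the numerator and denominator of $\widetilde h$, and the denominators of all matrix entries, remain nonzero polynomials in $x$. This gives $R$, $J$ and $h$. The two further properties hold for the derivatives of $e$ and are preserved by the substitution.
\end{proof}

Cancelling $h$ in~\eqref{eq:minors} gives
\begin{equation}\label{eq:pde}
\Delta_j\,\partial_if=\Delta_i\,\partial_jf\qquad\text{for all }i,j.
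\end{equation}
Also, $\Delta_j\ne0$ whenever $\partial_jf\ne0$. These are the only facts about $f$ that we use from now on.

\section{Lower bounds for garbling}\label{sec:garbling}

\subsection{Repeated squaring}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
The upper bound is Proposition~\ref{prop:power-upper}. For the lower bound, apply Theorem~\ref{thm:framework} to $f=x^D+y$. The minors $\Delta_x$ and $\Delta_y$ are polynomials of degree at most $(\ell-1)d+(d-1)\le md-1$. By~\eqref{eq:pde},
\[
\Delta_x=Dx^{D-1}\Delta_y,\qquad\Delta_y\ne0.
\]
Comparing degrees gives $D-1\le md-1$.
\end{proof}

\subsection{From encodings to branching programs}

\begin{proof}[Proof of Theorem~\ref{thm:abp}]
Apply Theorem~\ref{thm:framework}. Each entry of $R$ and $J$ has at most $(n+1)^d$ monomials. By Proposition~\ref{prop:MV}, each $\Delta_i$ has an ABP of size
\[
w=O\big(m^4d(n+1)^d\big).
\]
Its degree is at most $md$.

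Renumber the variables so that $\partial_1f\ne0$. Then $\Delta_1\ne0$. After translating the variables by an integer vector, we may assume that $\Delta_1(0)\ne0$.

Introduce new variables $\sigma$ and $\tau$, and put $z=(\sigma,0,\dots,0)+\tau x$. Define
\[
F=f(z),\qquad A=\Delta_1(z),\qquad B=\sum_{i=1}^nx_i\,\Delta_i(z).
\]
We have $\partial_\sigma F=(\partial_1f)(z)$ and $\partial_\tau F=\sum_ix_i(\partial_if)(z)$. So~\eqref{eq:pde} gives
\begin{equation}\label{eq:transport}
A\,\partial_\tau F=B\,\partial_\sigma F.
\end{equation}

Let $F_{u,v},A_{u,v},B_{u,v}\in\Q[x]$ be the coefficients of $\sigma^u\tau^v$, with the value zero for negative indices. Note that $F_{u,v}=0$ when $u+v>D$, and that each $F_{u,0}$ is a rational constant.

By interpolation, each $A_{u,v}$ and each $B_{u,v}$ is a rational linear combination of $(md+1)^2$ evaluations of $A$ or $B$ at integer values of $(\sigma,\tau)$. Such an evaluation turns $z$ into an affine function of $x$. Hence these coefficients have ABPs of size $O(m^2d^2nw)$.

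For $v\ge1$, comparing the coefficients of $\sigma^u\tau^{v-1}$ in~\eqref{eq:transport} gives
\[
\sum_{u',v'}\big(v'A_{u-u',\,v-v'}-u'B_{u-u'+1,\,v-1-v'}\big)F_{u',v'}=0.
\]
Write $(u',v')\prec(u,v)$ if $v'<v$, or if $v'=v$ and $u'<u$. The coefficient of $F_{u,v}$ in this equation is $vA_{0,0}=v\Delta_1(0)$, a nonzero rational number. Every other pair that contributes precedes $(u,v)$. Thus
\begin{equation}\label{eq:recurrence}
F_{u,v}=\sum_{(u',v')\prec(u,v)}C^{u,v}_{u',v'}\,F_{u',v'},
\end{equation}
where each $C^{u,v}_{u',v'}$ is a rational combination of one coefficient of $A$ and one coefficient of $B$.

Form a graph with a source, a sink, and a vertex $(u,v)$ for all $u,v\ge0$ with $u+v\le D$. It has three kinds of edges:
\begin{itemize}
\item from the source to $(u,0)$, labelled $F_{u,0}$;
\item from $(u',v')$ to $(u,v)$, for $v\ge1$ and $(u',v')\prec(u,v)$, labelled $C^{u,v}_{u',v'}$;
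\item from $(0,v)$ to the sink, labelled $1$.
\end{itemize}
The graph is acyclic. By~\eqref{eq:recurrence} and induction, the paths from the source to $(u,v)$ have total weight $F_{u,v}$. So the whole graph computes $\sum_vF_{0,v}$. This is the value of $F$ at $\sigma=0$, $\tau=1$, which is $f(x)$.

There are $O(D^4)$ edges. Replacing each by an ABP for its label gives size $O(D^4m^2d^2nw)$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Theorem~\ref{thm:IK} shows that (1) implies (2), and (2) is a special case of (3). Theorem~\ref{thm:abp} shows that (3) implies (1), since constant polynomials have trivial ABPs.
\end{proof}

\section{Lower bounds for private simultaneous messages}\label{sec:psm}

Let $k$ parties hold $n$ variables each, and put $\nu=kn$ and $N=2^n$. A multilinear polynomial has $N^k$ coefficients. The parties may compute rational functions of any degree, so the matrices $R$ and $J$ have no short description. We show that a short part of their Taylor expansion already determines $f$.

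\begin{lemma}[Few parameters]\label{lem:param}
Let $m\ge1$ and $P=m(m+n)N+\nu+2$. There are at most $\nu(m+1)^k$ pairs $(\Phi,\Phi_0)$ with the following properties.
\begin{enumerate}
\item $\Phi$ is a list of $N^k$ polynomials and $\Phi_0$ is a nonzero polynomial. All of them are over $\Q$, in $P$ variables, and of degree at most $4m\nu$.
\item Let $f$ be a nonconstant multilinear polynomial with a $k$-party arithmetic encoding of length at most $m$. Then the coefficient vector of $f$ is $\Phi(\theta)/\Phi_0(\theta)$ for one of the pairs and some $\theta\in\Q^P$ with $\Phi_0(\theta)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:framework} to $f$, and sort the rows by party. The \emph{type} of $f$ consists of the number of rows of each party and the index of a variable on which $f$ depends. There are at most $\nu(m+1)^k$ types. We construct one pair for each type that occurs. To simplify the notation, suppose that the chosen variable is $x_1$.

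\textbf{The parameters.}
Choose $a\in\Q^\nu$ such that all entries of $R$ and $J$ are defined at $a$ and $\Delta_1(a)\ne0$. Put $y=x-a$. Taylor expansion is a ring homomorphism from the rational functions defined at $a$ to
\[
\mathcal A=\Q[y_1,\dots,y_\nu]/(y_1^2,\dots,y_\nu^2).
\]
For an element $G$ of $\mathcal A$ and a set $S\subseteq[\nu]$, let $G_S$ be the coefficient of $\prod_{i\in S}y_i$.

By Theorem~\ref{thm:framework}(2), each row has $\ell-1+n$ entries that are not forced to vanish. Each of them depends on the variables of one party, so its image in $\mathcal A$ is given by $N$ coefficients. Let $\theta$ consist of all these coefficients, the point $a$, and the values $f(a)$ and $\partial_1f(a)$. These are at most $P$ numbers, and we pad $\theta$ with zeros.

Each $(\Delta_i)_S$ is a polynomial in $\theta$ of degree at most $m$ that depends only on the type. In particular, this holds for $\gamma=(\Delta_1)_\emptyset=\Delta_1(a)\ne0$.

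\textbf{Recovering $f$.}
Let $g(y)=f(a+y)$. This polynomial is multilinear, so its coefficients, and those of its partial derivatives, are unchanged in $\mathcal A$. The coefficients $g_\emptyset$ and $g_{\{1\}}$ are among the parameters.

For any other set $S$, let $i$ be the least element of $S\setminus\{1\}$, and put $S'=S\setminus\{i\}$. By~\eqref{eq:pde}, the identity $\Delta_1\,\partial_ig=\Delta_i\,\partial_1g$ holds in $\mathcal A$. Comparing the coefficients indexed by $S'$ gives
\begin{equation}\label{eq:jet}
\gamma\,g_S=\sum_{T\subseteq S'\setminus\{1\}}(\Delta_i)_{S'\setminus T}\;g_{T\cup\{1\}}\;-\sum_{\emptyset\ne T\subseteq S'}(\Delta_1)_T\;g_{S\setminus T}.
\end{equation}

Give the index $1$ weight $1$ and every other index weight $2$. Let $\kappa(S)\le2\nu$ be the total weight of $S$. Every coefficient of $g$ on the right of~\eqref{eq:jet} is indexed by a set of weight less than $\kappa(S)$. By induction on the weight, $\gamma^{\kappa(S)}g_S$ is a polynomial in $\theta$, depending only on the type and on $S$, of degree at most $m\kappa(S)+1$.

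Finally, $f(x)=g(x-a)$. So each coefficient of $f$, multiplied by $\Phi_0=\gamma^{2\nu}$, is a polynomial in $\theta$ of degree at most $2m\nu+1+\nu\le4m\nu$. These polynomials form $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psm}(2)]
Let $m=\lfloor\frac12N^{(k-1)/2}\rfloor$. Then $P=(\frac14+o(1))N^k$, which is less than $N^k$ for large $n$. For each pair in Lemma~\ref{lem:param}, the $N^k$ coordinates of $\Phi/\Phi_0$ are therefore algebraically dependent, and the image of this map lies in a hypersurface. Finitely many hypersurfaces, together with the line of constant polynomials, cannot cover $\Z^{N^k}$. Any integer point outside them gives the required polynomial.
\end{proof}

For Boolean functions we count zero patterns in place of dimensions.

\begin{proposition}\label{prop:count}
Let $1\le m\le2^\nu$. The number of functions $\varphi:\{0,1\}^\nu\to\{0,1\}$ whose multilinear extension has a $k$-party arithmetic encoding of length at most $m$ is at most
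\[
2^{O(\nu\,m(m+n)N+\nu^2)},
\]
with an absolute implied constant.
\end{proposition}

\begin{proof}
There are two constant functions. Let $f$ be the extension of any other such $\varphi$, and take $(\Phi,\Phi_0)$ and $\theta$ from Lemma~\ref{lem:param}.

For each $\xi\in\{0,1\}^\nu$, the value $\Phi_0(\theta)f(\xi)$ is a fixed linear combination of the coordinates of $\Phi(\theta)$. It vanishes exactly when $\varphi(\xi)=0$. So $\varphi$ is determined by the pair and by a zero pattern of $2^\nu$ polynomials of degree at most $4m\nu$ in $P$ variables.

By Proposition~\ref{prop:RBG}, each pair accounts for $2^{O(\nu P)}$ functions. The number of pairs is at most $\nu(m+1)^k=2^{O(\nu^2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psm}(3)]
Let $m=\lfloor cN^{(k-1)/2}/\sqrt n\rfloor$, where $c>0$ is small enough in terms of $k$. For large $n$, the exponent in Proposition~\ref{prop:count} is at most $N^k/2$. There are $2^{N^k}$ Boolean functions in total.
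\end{proof}

\begin{remark}
Proposition~\ref{prop:count} also applies when each of $\nu$ parties holds a single variable, so that $n=1$ and $N=2$. It shows that the multilinear extensions of almost all Boolean functions then need length $\Omega(2^{\nu/2}/\sqrt\nu)$. The Boolean functions themselves have protocols with $\nu^{O(\log\nu)}$ bits of communication~\cite{BPP26}.
\end{remark}

\end{document}
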